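\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\Q{\mathcal Q}\def\cS{\mathcal S}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Rigidity of the Gibbs measure]{Rigidity of the Gibbs measure for the cubic NLS on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the invariance of the Gibbs measure for the cubic Schr\"odinger equation on $\T^2$. Suppose that a stationary measure has a density, with finite logarithmic moments, with respect to a measure with independent Fourier coefficients of size $|k|^{-s}$, where $s_0<s<3/2$ and $s_0<1$. Then $s=1$, and the coefficients are asymptotically Gaussian with the variances of a Gibbs measure. For Gaussian data with $1<s<3/2$ we also obtain an almost sure polynomial rate of growth for the renormalized $H^s$ norm.
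\end{abstract}

\maketitle

\section{Introduction}
Following \cite{LRS}, Gibbs measures have been shown to be invariant under many defocusing nonlinear Schr\"odinger equations (NLS). This is the case on the circle and on $\T^2$ \cite{Bo2,Bo3,DNY}, and for radial data on the disc \cite{Tz1} and on the ball \cite{BB}. Invariance gives global solutions, logarithmic bounds and recurrence, but only for data of one regularity and with one kind of statistics. For integrable equations, the higher conservation laws provide invariant measures of other regularities \cite{Zh,TV}. We show here that on $\T^2$, in a range of regularities around that of the Gibbs measure, nothing of this kind happens: independence and stationarity force the Gibbs statistics at high frequency. We also give a rate at which smoother Gaussian ensembles are driven away from their initial state.

\subsection{The equation}
Let $\T^2=(\R/2\pi\Z)^2$. We study
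\begin{equation}\label{nls}
(i\partial_t+\Delta)u-|u|^2u=0,\qquad u(t,x)=\sum_{k\in\Z^2}u_k(t)e^{ik\cdot x}.
\end{equation}
For every $\sigma>0$, this equation is locally well-posed in $H^\sigma(\T^2)$, with solutions in $L^4_{t,x}$ \cite{Bo1}, and the solutions are global \cite{HK}. We write $\Phi(t)$ for the flow. In Fourier variables,
$$
i\dot u_k=|k|^2u_k+F_k+2\Big(\sum_l|u_l|^2\Big)u_k,\qquad
F_k=\sum_{\substack{k_1-k_2+k_3=k\\ k_2\notin\{k_1,k_3\}}}u_{k_1}\bar u_{k_2}u_{k_3}-|u_k|^2u_k .
$$
A polynomial in $u_k,\bar u_k$ is gauge invariant if it is unchanged by $u\mapsto e^{i\alpha}u$. The mass term does not contribute to the time derivative of such a polynomial. That derivative is therefore given by $L=L_0+L_1$, where $L_0,L_1$ are the real derivations defined by
$$
L_0u_k=-i|k|^2u_k,\qquad L_1u_k=-iF_k .
$$
The same $L$ describes the Wick ordered equation of \cite{Bo3}, which replaces \eqref{nls} when the mass is infinite.

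\subsection{Product measures and stationary measures}
Put $\jb k=(1+|k|^2)^{1/2}$. By a \emph{product measure of order $s$} we mean the law $\mu$ of a series
$$
\sum_{k\in\Z^2}\sqrt{n_k}\,\xi_k\,e^{ik\cdot x},\qquad C^{-1}\jb k^{-2s}\le n_k\le C\jb k^{-2s}.
$$
Here the $\xi_k$ are independent complex random variables with rotation invariant laws, such that
$$
\E|\xi_k|^2=1,\qquad m_j(k):=\E|\xi_k|^{2j}\le C^jj!\,.
$$
We assume no regularity of $n_k$ in $k$, and the law of $\xi_k$ may depend on $k$. When $n_k=\jb k^{-2s}$ and the $\xi_k$ are standard complex Gaussians, we write $\mu=\mu_s$. For $s>2/3$, the series $F_k$ converges in $L^p(\mu)$ for all $p<\infty$.

Let $\nu=\varrho\,\mu$ be a probability measure such that
\begin{equation}\label{log}
\int(\log^+\varrho)^q\,d\nu<\infty\qquad\text{for all }q<\infty .
\end{equation}
This holds if $\varrho\in L^p(\mu)$ for some $p>1$. We call $\nu$ \emph{stationary} if $\int LP\,d\nu=0$ for every gauge invariant polynomial $P$ in finitely many variables. The integral converges by Lemma~\ref{major} below. If $s>1$ and $\nu$ is invariant under $\Phi(t)$, then $\nu$ is stationary, as one sees by integrating in $\nu$ the identity $P(\Phi(t)u)-P(u)=\int_0^t(LP)(\Phi(t')u)\,dt'$. The Gibbs measure of \cite{Bo3} is stationary, with $s=1$.

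\subsection{Statement of the results}
\begin{theorem}\label{thm1}
There exist $s_0<1$ and $\delta>0$ with the following property. Let $\mu$ be a product measure of order $s\in\,]s_0,3/2[$. Suppose that there is a stationary probability measure $\nu=\varrho\mu$ satisfying \eqref{log}. Then:
\begin{itemize}
\item $s=1$.
\item There is a temperature $\Theta>0$ such that
$\displaystyle N^{-2}\sum_{|k|\le N}\big||k|^2n_k-\Theta\big|\le CN^{-\delta}$.
\item For every $j\ge 1$ one has
$\displaystyle N^{-2}\sum_{|k|\le N}|m_j(k)-j!|\le C_jN^{-\delta}$.
\end{itemize}
\end{theorem}

Since $j!$ is the corresponding moment of a standard complex Gaussian, most of the high modes are nearly distributed as under the free field at temperature $\Theta$. In particular, for $1<s<3/2$ the flow has no invariant probability measure with a density in $L^p(\mu_s)$, $p>1$.

The proof is quantitative. Fix a smooth function $\chi:[0,\infty[\,\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty[$, and set
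$$
E_K(u)=\sum_k\chi(|k|^2/K^2)\jb k^{2s}|u_k|^2 .
$$
The $H^s$ norm is infinite $\mu_s$ almost surely, so we measure its variation by the increments of $E_K$.

\begin{theorem}\label{thm2}
Let $1<s<3/2$ and $0<c<c(s):=\dfrac{6-4s}{30s-29}$. There is $A>0$ such that for every large $T$, outside a set of $\mu_s$ measure at most $e^{-T^c}$,
\begin{equation}\label{growth}
\max_{0\le t\le T}\big(E_K(\Phi(t)u)-E_K(u)\big)\ge T^c\qquad\text{for all dyadic }K\ge T^A .
\end{equation}
Moreover, for $\mu_s$ almost every $u$, \eqref{growth} holds for all sufficiently large $T$.
\end{theorem}

Note that $c(s)\to2$ as $s\to1$. Neither theorem involves a small parameter or a large box limit.

Theorem~\ref{thm1} is what Boltzmann's $H$-theorem predicts through the wave kinetic equation; see \cite{Na}, and \cite{Sp} for the collision invariants of that equation. The kinetic equation has been derived in a weakly nonlinear large box limit \cite{DH}. We borrow its heuristics, but we do not use it. The corresponding question for infinite Hamiltonian systems, whether regular stationary states are Gibbs states, is treated in \cite{FFL} after adding noise to the dynamics. Quasi-invariance of the measures $\mu_s$ under Hamiltonian flows was introduced in \cite{Tz2}. We refer to \cite{ST} for NLS, and to \cite{Coe} for regimes where it fails. The change of variables in Section~\ref{ode} and the normal form in Section~\ref{tails} come from this line of work. The solutions of \eqref{nls} with large growth of Sobolev norms in \cite{CKSTT,GK} also rely on resonant rectangles. They start from specially prepared data, while Theorem~\ref{thm2} concerns typical data.

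Let us say what is not proved. We do not show that the Gibbs measure is ergodic, and we do not treat the three dimensional problem. We cannot remove \eqref{log}, nor reach $s\ge3/2$. Finally, Theorem~\ref{thm2} concerns a renormalized norm, and does not imply that a finite Sobolev norm is unbounded.

\subsection{Plan of the paper and notation}
Both theorems follow from one construction. At each scale $N$ we build a polynomial of size one whose derivative along \eqref{nls} is a nonnegative constant, up to an error of about $N^{1/2-s}$. If the statistics at scale $N$ are far from equilibrium, the constant is of order $N^{2-2s}$. Sections~\ref{poly} and \ref{good} contain the estimates needed for this construction, which is carried out in Section~\ref{drift}. Theorem~\ref{thm1} is proved in Section~\ref{rigid}, and Theorem~\ref{thm2} in Sections~\ref{ode} to \ref{end}.

We always assume $9/10<s<3/2$. In Sections~\ref{poly} to \ref{ode}, $k_0\in\R^2$ is large, $N=|k_0|$, and $B$ is the set of lattice points of the disc of center $k_0$ and radius $N/10$. We fix a small $\varepsilon>0$. The notation $X\lessapprox X'$ means
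$$
X\le C N^{C_0(\varepsilon+(1-s)_+)}X',
$$
where $C_0$ is an absolute constant and $C$ does not depend on $k_0$. Elementary convolution estimates give, for $|l|\lesssim N^3$,
\begin{equation}\label{conv}
\sum_{|y|\lesssim N^3}n_y\lessapprox1,\qquad
\sum_{y\pm y'=l}n_yn_{y'}\lessapprox\jb l^{-2s},\qquad
\sum_{k_1-k_2+k_3=l}n_{k_1}n_{k_2}n_{k_3}\lessapprox\jb l^{-2s}.
\end{equation}
For $s>1$ these bounds hold with $\lesssim$, without restriction on $y$ and $l$.

A \emph{square} is a quadruple
$$
Q=(a,b,c,d)=(a,\;a+e,\;a+e+e^\perp,\;a+e^\perp),\qquad e\in\Z^2\setminus\{0\},
$$
where $e^\perp$ is $e$ rotated by $\pi/2$. Squares are resonant:
$$
a-b+c-d=0,\qquad |a|^2-|b|^2+|c|^2-|d|^2=0 .
$$
We denote by $\Q$ the set of squares with vertices in $B$. Any two labelled vertices determine a square. Hence $\#\Q\sim N^4$, and each point belongs to $O(N^2)$ squares of $\Q$.

\section{Polynomials in independent variables}\label{poly}
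\subsection{Majorants}
From now on we use the variables $\xi_k=u_k/\sqrt{n_k}$. A polynomial is a possibly infinite sum of monomials of bounded degree in $\xi_k,\bar\xi_k$, and constants may depend on the degree. Let $P^+$ be obtained from $P$ by replacing each coefficient by its modulus, and the $\xi_k$ by independent standard complex Gaussians $g_k$. We set
$$
\|P\|=(\E|P^+|^2)^{1/2}.
$$
A monomial is \emph{neutral} if it is a product of factors $|\xi_k|^2$.

\begin{lemma}\label{major}
{\rm(i)} $\|P\|$ increases with the moduli of the coefficients. It grows by at most a bounded factor if each monomial is multiplied by a neutral monomial of bounded degree. If no monomial contains both $\xi_k$ and $\bar\xi_k$, it is comparable to the $\ell^2$ norm of the coefficients.

{\rm(ii)} $\|PP'\|\lesssim\|P\|\|P'\|$, and $\sum_k(\|\partial_{\xi_k}P\|^2+\|\partial_{\bar\xi_k}P\|^2)\lesssim\|P\|^2$.

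{\rm(iii)} If $P$ has degree $d$, then $\|P\|_{L^p(\mu)}\lesssim p^{d/2}\|P\|$ for $p\ge2$.

{\rm(iv)} If $\|P\|_{L^p(\mu)}\le\Lambda p^q$ for all $p\geq 2$ and \eqref{log} holds, then $\int|P|\,d\nu\le C_{q,\nu}\Lambda$.
\end{lemma}

\begin{proof}
The Gaussian expectation of a monomial vanishes unless the monomial is neutral, and in that case it lies between $1$ and a constant. Expanding $|P^+|^2$ gives (i). Part (ii) follows from hypercontractivity and from the boundedness of the number operator on polynomials of bounded degree; see \cite{Ja}.

For even $p$, expand $|P|^p$. Only neutral monomials have a nonzero $\mu$ expectation, and $m_j(k)\le C^j\E|g_k|^{2j}$. Thus $\|P\|_{L^p(\mu)}\lesssim\|P^+\|_{L^p}$, and hypercontractivity gives (iii). In (iv), the function $\exp(c(|P|/\Lambda)^{1/q})$ has a bounded $\mu$ integral for some $c>0$. It then suffices to use the inequality $x\varrho\le C\exp(cx^{1/q})+C\varrho(\log^+\varrho)^q$.
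\end{proof}

\subsection{Sums over squares}
Let $\cS\subset\Q$, and let $(v_1,v_2,v_3,v_4)$ be a fixed rearrangement of the vertices $(a,b,c,d)$. Let $\eta_i$ be either $\xi_{v_i}$ or $\bar\xi_{v_i}$, the choice being the same for all squares. We denote by $\partial_i$ the derivative with respect to $\bar\eta_i$. Below, sums are over $Q\in\cS$, and maxima are over the vertices of these squares.

\begin{lemma}\label{contract}
Let $P_v,P'_v$ be polynomials indexed by the vertices. Suppose that the coefficients of $P_Q$ are bounded in modulus by those of $P_{v_1}$. Then
\begin{equation}\label{A}
\Big\|N^{-2}\sum_Q\eta_2\eta_3\eta_4P_Q\Big\|\lesssim\max_v\|P_v\|+N^{-2}\sum_Q\|\partial_2\partial_3\partial_4P_Q\|
\end{equation}
and
\begin{multline}\label{B}
\Big\|N^{-2}\sum_Q\eta_3\eta_4P_{v_1}P'_{v_2}\Big\|\lesssim\max_v\|P_v\|\max_v\|P'_v\|\\
+N^{-2}\sum_Q\Big(\|\partial_3\partial_4P_{v_1}\|\|P'_{v_2}\|+\|P_{v_1}\|\|\partial_3\partial_4P'_{v_2}\|\Big).
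\end{multline}
\end{lemma}

\begin{proof}
We may suppose that the coefficients are nonnegative, that the variables are Gaussian, and that $\|P_v\|,\|P'_v\|\le1$. Multiplication by $\eta_i$ is the sum of $\partial_i$ and of the creation operator $\delta_i=\eta_i-\partial_i$. Operators attached to different vertices of a square commute. In bounded degree, a sum $\sum_v\delta_vR_v$ has squared norm $\lesssim\sum_v\|R_v\|_{L^2}^2$, and this bound can be iterated. We expand the products of the $\eta_i$ and sort the terms by the number of creation operators.

If there are at least two of them, their vertices determine $Q$. The squared norm is then $\lesssim N^{-4}\#\cS\lesssim1$.

Suppose that there is exactly one, say $\delta_4$. Each $v_4$ belongs to $O(N^2)$ squares. By Cauchy--Schwarz, the squared norm in \eqref{A} is
$$
\lesssim N^{-2}\sum_Q\|\partial_2\partial_3P_{v_1}\|^2\lesssim N^{-2}\sum_{v_1}\|P_{v_1}\|^2\lesssim1,
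$$
where we used Lemma~\ref{major}(ii). Similarly,
\begin{equation}\label{one}
\sum_Q\big(\|\partial_iP_{v_1}\|^2+\|\partial_iP'_{v_2}\|^2\big)\lesssim N^2,\qquad i=3,4 .
\end{equation}
So in \eqref{B} the squared norm is $\lesssim N^{-2}\sum_Q\|\partial_3(P_{v_1}P'_{v_2})\|^2\lesssim1$.

If there is no creation operator, we use the triangle inequality. This produces the last terms of \eqref{A} and \eqref{B}, together with $N^{-2}\sum_Q\|\partial_3P_{v_1}\|\|\partial_4P'_{v_2}\|$ and its analogue with $3$ and $4$ exchanged. These are $O(1)$ by Cauchy--Schwarz and \eqref{one}.
\end{proof}

\section{A normal form for most of the modes}\label{good}
\subsection{Counting}
We use two classical facts. A circle $|X|^2=m$ carries $O(\jb m^\varepsilon)$ lattice points. For $l\in\Z^2\setminus\{0\}$, a line $l\cdot X=m$ carries $O(1+R\gcd(l)/|l|)$ lattice points in any disc of radius $R$. Here $\gcd(l)$ is the greatest common divisor of the coordinates of $l$, and
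$$
\sum_{0<|l|\le R}\frac{\gcd(l)}{|l|}\lesssim R\log(2+R).
$$

\begin{lemma}\label{count}
Let $1\le R\le R'$. Let $X,X'\in\Z^2\setminus\{0\}$ range over discs of radii $R$ and $R'$, whose centers are $O(R'^3)$. For every $m$, the equation $X\cdot X'=m$ has $O(RR'^{1+\varepsilon})$ solutions.
\end{lemma}

\begin{proof}
If $X_2X_2'\ne0$, fix $X_1,X_1'$ and apply the divisor bound. If $X_2X_2'=0$ and $m\ne0$, there are $O(R'^\varepsilon)$ choices of $(X_1,X_1')$ and $O(R')$ choices of $(X_2,X_2')$. If $X_2X_2'=m=0$, the two vectors lie on different coordinate axes.
\end{proof}

\subsection{Good modes}
Put $f_k=F_k/\sqrt{n_k}$, so that $L_1\xi_k=-if_k$. We call $-n_k|\xi_k|^2\xi_k$ the diagonal part of $f_k$. By \eqref{conv},
\begin{equation}\label{f}
\|f_k\|\lessapprox1\qquad\text{for }|k|\lesssim N^3 .
\end{equation}
For $v\in B$ and $k_1-k_2+k_3=v$, let
$$
\Omega=|k_1|^2-|k_2|^2+|k_3|^2-|v|^2=-2(v-k_1)\cdot(v-k_3).
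$$
Let $\sum'$ denote the sum over such triples with $\Omega\ne0$ and $|k_i|\le N^3$. We define
\begin{align*}
z_v&=\sideset{}{'}\sum\frac1\Omega\Big(\frac{n_{k_1}n_{k_2}n_{k_3}}{n_v}\Big)^{1/2}\xi_{k_1}\bar\xi_{k_2}\xi_{k_3},\\
r_v&=f_v-\sideset{}{'}\sum\Big(\frac{n_{k_1}n_{k_2}n_{k_3}}{n_v}\Big)^{1/2}\xi_{k_1}\bar\xi_{k_2}\xi_{k_3}.
\end{align*}
Then
\begin{equation}\label{hom}
L_0z_v=-i|v|^2z_v-i(f_v-r_v).
\end{equation}
A mode which is nearly orthogonal to a short lattice vector is strongly coupled to the low frequencies. The next lemma shows that most modes escape this coupling.

\begin{lemma}\label{goodlemma}
There is a set $G\subset B$ with $\#(B\setminus G)\lesssim N^{2-\varepsilon}$ such that
$$
\|r_v\|+\|z_v\|+\|L_1z_v\|\lessapprox N^{1/2-s},\qquad v\in G .
$$
\end{lemma}

\begin{proof}
Write $l=v-k_1=k_3-k_2$, and set
$$
S(v)=\sum\frac{n_{k_1}\big(n_{k_3}+\jb{k_1+k_3}^{-2s}\big)+\jb l^{-2s}(n_{k_2}+n_{k_3})}{\jb\Omega^2}.
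$$
The sum is over $k_1-k_2+k_3=v$ with $k_2\notin\{k_1,k_3\}$ and $|k_i|\le N^3$. This set of triples is symmetric in $k_1,k_3$, and $n_{k_2}n_{k_3}\lesssim\jb l^{-2s}(n_{k_2}+n_{k_3})$. Hence
\begin{equation}\label{pairs}
\sum n_{k_i}n_{k_{i'}}\jb\Omega^{-2}\lesssim S(v),\qquad i\ne i' .
\end{equation}

{\bf Step 1. Choice of $G$.} Put $H_l=N^{1-2\varepsilon}/|l|$. Let $G_0$ be the set of $v\in B$ such that
$$
|l\cdot(v-\iota l)|\ge H_l\qquad\text{for }\iota\in\{0,1\}\text{ and }0<|l|\le N^{1/2}.
$$
The values of $l\cdot v$ are multiples of $\gcd(l)$. Therefore
$$
\#(B\setminus G_0)\lesssim\sum_{0<|l|\le N^{1/2}}\Big(1+\frac{H_l}{\gcd(l)}\Big)\frac{N\gcd(l)}{|l|}\lesssim N^{2-\varepsilon}.
$$
We claim that
\begin{equation}\label{mean}
\sum_{v\in G_0}S(v)\lessapprox N^{3-2s}.
\end{equation}
For fixed $k_1,k_3$ and $\Omega$, the point $2v-k_1-k_3$ lies on a fixed circle. Thus the first part of the numerator contributes $\lessapprox1$ to \eqref{mean}.

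In the second part, let $y$ be $k_3$ or $k_2$. The weight is $\jb l^{-2s}n_y$, with $l\neq0$, and $\Omega=-2l\cdot(v-\iota l-y)$ with $\iota=0$ or $1$. Suppose first that $|l|^2\jb y\le N^{1-3\varepsilon}$. Then $|\Omega|\ge H_l\ge\gcd(l)$ on $G_0$, so that
$$
\sum_{v\in G_0}\jb\Omega^{-2}\lesssim\frac{N\gcd(l)}{|l|}\cdot\frac1{\gcd(l)H_l}=N^{2\varepsilon}.
$$
These pairs $(l,y)$ contribute $\lessapprox1$. For the remaining pairs we use $\sum_{v}\jb\Omega^{-2}\lesssim1+N\gcd(l)/|l|$. The dyadic block $|l|\sim R_1$, $\jb y\sim R_2$ contributes
$$
\lessapprox1+NR_1^{1-2s}R_2^{2-2s}=1+N(R_1^2R_2)^{2-2s}R_1^{2s-3}\lessapprox N^{3-2s},
$$
since $R_1^2R_2\gtrsim N^{1-3\varepsilon}$ and $s<3/2$. This proves \eqref{mean}. By Markov's inequality, after removing $O(N^{2-\varepsilon})$ more points we obtain a set $G$ on which $S(v)\lessapprox N^{1-2s}$.

{\bf Step 2. Bounds for $r_v$ and $z_v$.} One of the $k_i$ has size $\gtrsim N$, so \eqref{pairs} gives $\|z_v\|^2\lesssim S(v)$. The same bound holds for the part of $r_v$ with $\Omega=0$ and $|k_i|\le N^3$. The diagonal part has norm $O(N^{-2s})$. In the remaining terms, two frequencies are $\gtrsim N^3$, and the squared norm is $\lessapprox N^{2s}N^{3(2-4s)}\lessapprox N^{-4}$.

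{\bf Step 3. Bound for $L_1z_v$.} This polynomial is obtained by replacing one factor of $z_v$, of frequency $x$, by $-if_x$ or its conjugate. The diagonal parts of the $f_x$ contribute $O(\|z_v\|)$ by Lemma~\ref{major}(i). For the rest, we apply Wick's product formula to the majorant. Zero, one or two of the other factors of $z_v$ may be contracted with factors of $f_x$.

If there is no contraction, the frequencies in $f_x$ determine $x$. The norm is then $\lesssim\|z_v\|\max_x\|f_x\|$, and we use \eqref{f}.

Suppose that there is one contraction, at frequency $y$. Let $w$ be the frequency left in $z_v$, and $y_1,y_2$ those left in $f_x$. The coefficient is bounded by
$$
C\Big(\frac{n_wn_{y_1}n_{y_2}}{n_v}\Big)^{1/2}\sum_y\frac{n_y}{|\Omega|}.
$$
A signed sum of $y_1,y_2$ equals $l_w$, where $l_w=v-w$ if $w$ is $k_1$ or $k_3$, and $l_w=v+w=k_1+k_3$ if $w$ is $k_2$. By \eqref{conv} and Cauchy--Schwarz in $y$, the squared norm is
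$$
\lessapprox\sum_{w,y}\frac{n_w}{n_v}\,\jb{l_w}^{-2s}\,\frac{n_y}{\Omega^2}.
$$
Where $|l_w|\ge N/4$, we have $\jb{l_w}^{-2s}\lesssim n_v$ and we use \eqref{pairs}. Elsewhere $n_w\lesssim n_v$, and $\jb{l_w}^{-2s}n_y$ is one of the weights in $S(v)$, up to exchanging $k_1$ and $k_3$. The sum is thus $O(S(v))$.

If there are two contractions, at frequencies $y,y'$, we obtain a multiple of $g_v$. Its coefficient is $\lesssim\sum n_yn_{y'}/|\Omega|\lessapprox S(v)^{1/2}$, by Cauchy--Schwarz and \eqref{pairs}. The lemma follows.
\end{proof}

\section{An observable with a definite drift}\label{drift}
Fix $j\ge0$. For $Q=(a,b,c,d)\in\Q$, set
$$
\theta_j(Q)=\frac{(j+1)m_j(a)}{n_a}-m_{j+1}(a)\Big(\frac1{n_b}-\frac1{n_c}+\frac1{n_d}\Big),\qquad\pi_Q=(n_an_bn_cn_d)^{1/2}.
$$
In particular $\theta_0(Q)=n_a^{-1}-n_b^{-1}+n_c^{-1}-n_d^{-1}$. Let $\cS$ be the set of squares with all vertices in $G$, so that $\#(\Q\setminus\cS)\lesssim N^{4-\varepsilon}$. Define
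$$
Y=-N^{-2}\sum_{Q\in\cS}\operatorname{sgn}(\theta_j(Q))\operatorname{Im}\big(|\xi_a|^{2j}\xi_a\bar\xi_b\xi_c\bar\xi_d\big),\qquad
\kappa=2N^{-2}\sum_{Q\in\cS}\pi_Q|\theta_j(Q)| .
$$
For a family $\varphi=(\varphi_v)_{v\in G}$ we write $D_\varphi Y=\sum_v(\varphi_v\partial_{\xi_v}Y+\bar\varphi_v\partial_{\bar\xi_v}Y)$. We set $Z=D_zY$. Both $Y$ and $Z$ are gauge invariant polynomials in finitely many variables.

\begin{proposition}\label{main}
For all $p\ge2$,
$$
\|Z\|_{L^p(\mu)}+\|L(Y-Z)-\kappa\|_{L^p(\mu)}\lessapprox p^{j+4}N^{1/2-s}.
$$
\end{proposition}

\begin{proof}
Put $\rho=N^{1/2-s}$. Since squares are resonant, $L_0Y=0$. Together with \eqref{hom}, this gives $L_0Z=D_{-i(f-r)}Y$. Consequently
\begin{equation}\label{split}
L(Y-Z)=D_{-ir}Y-D_{L_1z}Y-D^2Y(z,-if),
\end{equation}
where $D^2Y$ is the second real differential of $Y$.

In each term of $Z$ and of \eqref{split}, the derivatives fall on one or two vertices of a square. We call these vertices marked. If $a$ is not marked, we discard $|\xi_a|^{2j}$ by Lemma~\ref{major}(i). If $a$ is marked, it carries an additional monomial in $\xi_a,\bar\xi_a$. This monomial has bounded norm and commutes with the derivatives at the other vertices. We may therefore apply Lemma~\ref{contract} and ignore it.

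We first observe that, for every choice of conjugations,
\begin{equation}\label{der}
\begin{aligned}
\|\partial_2\partial_3f_{v_1}\|+\|\partial_2\partial_3\partial_4f_{v_1}\|&\lesssim N^{-2s},\\
\|\partial_2\partial_3z_{v_1}\|+\|\partial_2\partial_3\partial_4z_{v_1}\|&\lesssim N^{-2s}|e|^{-2}.
\end{aligned}
\end{equation}
Indeed, once two of $k_1,k_2,k_3$ are prescribed vertices, the third one is determined and lies within $3N/10$ of $k_0$. Moreover all the frequencies belong to $a+\Z e+\Z e^\perp$, so that $\Omega$ is a multiple of $|e|^2$. We shall combine \eqref{der} with
\begin{equation}\label{sums}
N^{-2}\sum_QN^{-2s}\lessapprox1,\qquad N^{-2}\sum_QN^{-2s}|e|^{-2}\lessapprox\rho .
\end{equation}
For instance, \eqref{A} and Lemma~\ref{goodlemma} now give $\|Z\|\lessapprox\rho$.

{\bf The first term of \eqref{split}.} The polynomial $r_a$ contains the term $2\pi_Qn_a^{-1}\xi_b\bar\xi_c\xi_d$, and similarly at the other vertices of $Q$. When these terms are inserted in the summand of $Y$ indexed by the same $Q$, the neutral contributions add up to
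\begin{multline*}
\mathcal D=2N^{-2}\sum_{Q\in\cS}\operatorname{sgn}(\theta_j(Q))\,\pi_Q\bigg[\frac{(j+1)|\xi_a|^{2j}|\xi_b\xi_c\xi_d|^2}{n_a}\\
-|\xi_a|^{2j+2}\Big(\frac{|\xi_c\xi_d|^2}{n_b}-\frac{|\xi_b\xi_d|^2}{n_c}+\frac{|\xi_b\xi_c|^2}{n_d}\Big)\bigg].
\end{multline*}
After $\mathcal D$ is removed, the third derivatives in \eqref{A} vanish. Hence $\|D_{-ir}Y-\mathcal D\|\lesssim\max_{v\in G}\|r_v\|\lessapprox\rho$.

By independence, $\E\mathcal D=\kappa$. Each variable occurs in $O(N^2)$ terms of $\mathcal D$, and their coefficients are $O(N^{-2-2s})$. Revealing the variables one at a time, we write $\mathcal D-\kappa$ as a sum of $O(N^2)$ martingale differences, each of $L^p$ norm $O(p^{j+3}N^{-2s})$. Burkholder's inequality gives
\begin{equation}\label{burk}
\|\mathcal D-\kappa\|_{L^p(\mu)}\lesssim p^{j+4}N^{1-2s}.
\end{equation}

{\bf The third term of \eqref{split}.} If two different vertices are marked, we use \eqref{B}, \eqref{f}, \eqref{der} and \eqref{sums}. The result is $\lessapprox\rho$. Otherwise $a$ is marked twice, and we use \eqref{A} for the product of $z_a$ and $f_a$, with possible conjugations. Among the three derivatives, at least two fall on the same factor. So the third derivative of the product has norm $\lessapprox N^{-2s}(\rho+|e|^{-2})$, and the result is again $\lessapprox\rho$.

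{\bf The second term of \eqref{split}.} By \eqref{A} and Lemma~\ref{goodlemma}, it is enough to show that
\begin{equation}\label{third}
N^{-2}\sum_Q\|\partial_2\partial_3\partial_4L_1z_{v_1}\|\lessapprox\rho .
\end{equation}
As before, let $x$ be the frequency at which $f_x$ is inserted in $z_{v_1}$. If the three derivatives fall on $f_x$, then $x$ is determined, $|x|\sim N$, and the norm is $\lesssim N^{-2s}\|z_{v_1}\|$. If two of them fall on $z_{v_1}$, then $x$ is again determined, and the norm is $\lesssim N^{-2s}|e|^{-2}\|f_x\|$. Both cases are acceptable by \eqref{sums}.

In the last case, one derivative, say $\partial_2$, falls on $z_{v_1}$, and two fall on $f_x$. Let $w$ and $w'$ be the frequencies left in $z_{v_1}$ and in $f_x$. Then $w$ determines $x$ and $w'$, and the map $w\mapsto w'$ is injective. The factors $n_x$ cancel, and the norm is
$$
\lesssim N^{-2s}\sum_w\frac{\sqrt{n_wn_{w'}}}{|\Omega|}\lessapprox N^{-2s}\Big(\sum_w\frac{n_w}{\Omega^2}\Big)^{1/2}.
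$$
Here $-\Omega/2$ is nonzero and equals one of
$$
(v_1-v_2)\cdot(v_1-w),\qquad(v_1-v_2)\cdot(v_2-w),\qquad(v_1-w)\cdot(w-v_2).
$$
For fixed $w$, Lemma~\ref{count} gives $\sum_Q\Omega^{-2}\lessapprox N^2$. By Cauchy--Schwarz in $Q$, the contribution to \eqref{third} is $\lessapprox N^{-2}N^{-2s}N^2N=N^{1-2s}\le\rho$.

Since $L(Y-Z)$ has degree $2j+8$, the proposition follows from \eqref{burk} and Lemma~\ref{major}(iii).
\end{proof}

\section{Proof of Theorem~\ref{thm1} (rigidity)}\label{rigid}
\subsection{Approximate collision invariants}
Let $\mathcal P$ be the space of functions $\alpha|k|^2+\beta\cdot k+\gamma$. They satisfy $h(a)+h(c)=h(b)+h(d)$ on every square. We need a stable converse.

\begin{lemma}\label{coll}
For $N$ large and every $h:B\to\R$,
$$
\min_{P\in\mathcal P}N^{-2}\sum_{k\in B}|h(k)-P(k)|\le CN^{-4}\sum_{Q\in\Q}|h(a)-h(b)+h(c)-h(d)| .
$$
\end{lemma}

\begin{proof}
Suppose not. Then along a sequence with $N\to\infty$ there are functions $h$ for which the left side equals $1$ and is attained at $P=0$, while the normalized sum on the right tends to $0$. Rescale the discs to the unit disc.

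Each point of the closed unit disc has a relative neighborhood $U$, and an open set $V$ of side vectors, such that for $a\in U$ and $e\in V$ the other three vertices lie in the open disc. Average $h(a)-h(b)+h(c)-h(d)$ in $e$, with a smooth weight supported in $V$. We find that, in the mean over $U$, $h(a)$ differs by $o(1)$ from a sum of three discrete convolutions of $h$ with smooth kernels. Those coming from $b$ and $d$ run over the whole lattice. The one coming from $c$ runs over the class of $a$ modulo the sublattice of points with even sum of coordinates. On each of the two classes, these convolutions are restrictions of functions bounded in every $C^m$.

Finitely many sets $U$ cover the closed disc. Along a subsequence, $h$ therefore converges in the mean on the two classes to smooth functions $h_0$ and $h_1$. The vertices $a,c$ lie in the same class, and so do $b,d$. All four combinations occur with positive density. Hence
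$$
h_i(a)+h_i(c)=h_{i'}(b)+h_{i'}(d),\qquad i,i'\in\{0,1\},
$$
for all real squares in the disc. Letting $e\to0$, we obtain first $h_0=h_1$, and then $\nabla^2h_0(e,e^\perp)=0$ for all $e$. So the Hessian of $h_0$ is a scalar matrix at each point, and cross differentiation shows that it is constant. Thus $h_0\in\mathcal P$, which contradicts the normalization.
\end{proof}

\subsection{End of the proof}
Stationarity gives $\int L(Y-Z)\,d\nu=0$. By Proposition~\ref{main} and Lemma~\ref{major}(iv), $\kappa\lessapprox N^{1/2-s}$. We have $\pi_Q\sim N^{-4s}$ and $|\theta_j|\lesssim N^{2s}$, and only $O(N^{4-\varepsilon})$ squares are missing from $\cS$. Therefore
$$
N^{-4}\sum_{Q\in\Q}|\theta_j(Q)|\lesssim N^{2s}\big(N^{s-3/2+C_0(\varepsilon+(1-s)_+)}+N^{-\varepsilon}\big).
$$
Choose $s_0\in\,]9/10,1[$ such that $C_0(1-s_0)<1/4$, and then $\varepsilon$ small in terms of $s$. For some $\delta=\delta(s)>0$, which we are free to decrease, we obtain
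\begin{equation}\label{defect}
N^{-4}\sum_{Q\in\Q}|\theta_j(Q)|\le C_jN^{2s-\delta}.
\end{equation}

Take $j=0$ and apply Lemma~\ref{coll} to $h(k)=1/n_k$. For every large $k_0$ there are $\alpha,\beta,\gamma$, depending on $k_0$, such that the mean of $|n_k^{-1}-\alpha|k|^2-\beta\cdot k-\gamma|$ over $B$ is $O(N^{2s-\delta})$. If two centers are at distance at most $N/20$, their discs have in common a disc of radius $\gtrsim N$. By the equivalence of norms on $\mathcal P$, the corresponding coefficients $\alpha,\beta,\gamma$ differ by
$$
O(N^{2s-2-\delta}),\qquad O(N^{2s-1-\delta}),\qquad O(N^{2s-\delta})
$$
respectively. We sum these differences along chains having $O(1)$ discs at each dyadic scale. This gives $\beta=O(N^{2s-1-\delta})$ and $\gamma=O(N^{2s-\delta})$.

If $s>1$, we may suppose $\delta<2s-2$, and we also get $\alpha=O(N^{2s-2-\delta})$. This contradicts $n_k^{-1}\sim N^{2s}$. If $s\le1$, then $\alpha$ converges as $|k_0|\to\infty$ to some $\alpha_\infty$, and
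$$
N^{-2}\sum_{k\in B}\big|n_k^{-1}-\alpha_\infty|k|^2\big|\lesssim N^{2s-\delta}.
$$
Since $n_k^{-1}\sim N^{2s}$, this forces $s=1$ and $\alpha_\infty>0$. Covering the dyadic annuli by discs, we obtain the second assertion of the theorem with $\Theta=1/\alpha_\infty$.

Finally,
$$
\theta_j(Q)=n_a^{-1}\big((j+1)m_j(a)-m_{j+1}(a)\big)+m_{j+1}(a)\theta_0(Q).
$$
Each $a$ with $|a-k_0|\le N/20$ is the first vertex of $\gtrsim N^2$ squares of $\Q$. By \eqref{defect}, the mean of $|(j+1)m_j(a)-m_{j+1}(a)|$ over these $a$ is $O(N^{-\delta})$. As $m_1=1$, induction on $j$ gives the third assertion. Theorem~\ref{thm1} is proved.\qed

\section{Growth for the finite dimensional approximations}\label{ode}
In the rest of the paper, $1<s<3/2$ and $\mu=\mu_s$. Let $\Pi_M$ be the projection on the frequencies $|k|\le M$. Let $u^M(t)$ be the solution of
\begin{equation}\label{gal}
(i\partial_t+\Delta)u^M-\Pi_M(|u^M|^2u^M)=0,\qquad u^M(0)=\Pi_Mu .
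\end{equation}
It is global, by conservation of mass. From now on $L$ denotes the derivation associated with \eqref{gal}, which amounts to restricting all the frequencies to $|k|\le M$. Our bounds on the error terms used only moduli of coefficients, and $\mathcal D$ is unchanged when $M\ge2N$. Thus Proposition~\ref{main} holds uniformly in $M\ge2N$.

Set $E(u)=\sum_k\jb k^{2s}|u_k|^2$ and $I^M(t)=E(u^M(t))-E(u^M(0))$. The law of $\Pi_Mu$ has a density proportional to $e^{-E}$, and \eqref{gal} preserves Lebesgue measure. A change of variables gives, for $\psi\ge0$,
\begin{equation}\label{liou}
\int_{\{I^M(t)\le\lambda\}}\psi(u^M(t))\,d\mu_s\le e^\lambda\int\psi(\Pi_Mu)\,d\mu_s .
\end{equation}

\begin{proposition}\label{odeprop}
Let $0<c<c(s)$ and $\lambda=2T^c$. For $T$ large and $M\ge M_0(T)$, the set
$$
\Sigma_M=\{u:\ I^M(t)\le\lambda\text{ for all }t\in[0,T]\}
$$
satisfies $\mu_s(\Sigma_M)\le e^{-\lambda}$.
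\end{proposition}

\begin{proof}
We have $1/c(s)=\frac12+(2s-2)\frac{8}{3-2s}$. So we can choose $\tau>8/(3-2s)$ such that $\frac12+(2s-2)\tau<1/c$. We use Section~\ref{drift} with $j=0$, $N=\lambda^\tau$ and $k_0=(N,0)$. The Hessian of $|x|^{2s}$ is not a scalar matrix, so this function does not satisfy $h(a)+h(c)=h(b)+h(d)$ on all the squares of a disc. By convergence of Riemann sums, $\kappa\sim N^{2-2s}$. For $\varepsilon$ small enough, Proposition~\ref{main} gives
\begin{equation}\label{small}
\|Z\|_{L^\lambda}+\|L(Y-Z)-\kappa\|_{L^\lambda}=o(\kappa),\qquad T\to\infty .
\end{equation}

We next bound $Y$. Up to a constant factor, $|\nabla Y|^2=D_\varphi Y$ with $\varphi_v=\partial_{\bar\xi_v}Y$, and $\|\varphi_v\|\lesssim N^{-1}$. We treat this polynomial as we treated $D_{-ir}Y$. Its neutral part has mean $O(1)$, and fluctuations $O(p^4N^{-1})$ in $L^p$. The rest has norm $O(N^{-1})$ by \eqref{A}. Since $\lambda^4\le N$, we obtain $\|\nabla Y\|_{L^\lambda}\lesssim1$. The Gaussian Poincar\'e inequality $\|Y-\E Y\|_{L^p}\lesssim\sqrt p\,\|\nabla Y\|_{L^p}$ and $\E Y=0$ then give $\|Y\|_{L^\lambda}\lesssim\sqrt\lambda$.

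Along a solution of \eqref{gal},
$$
T\kappa=\Big[(Y-Z)(u^M(t))\Big]_{t=0}^{t=T}-\int_0^T\big(L(Y-Z)-\kappa\big)(u^M(t))\,dt .
$$
Take the norm in $L^\lambda(\Sigma_M,\mu_s)$. By \eqref{liou}, passing from time $t$ to time $0$ costs only a bounded factor. Using \eqref{small}, we find
$$
T\kappa\,\mu_s(\Sigma_M)^{1/\lambda}\lesssim\sqrt\lambda+o(T\kappa).
$$
The choice of $\tau$ ensures that $\sqrt\lambda=o(T\kappa)$. Hence $\mu_s(\Sigma_M)^{1/\lambda}$ tends to zero as $T\to\infty$, uniformly in $M\ge2N$. This proves the proposition.
\end{proof}

\section{The contribution of the high frequencies}\label{tails}
We must still exclude that the growth in Proposition~\ref{odeprop} takes place near the truncation frequency $M$. In this section $N$ is dyadic, and
$$
\omega(k)=\jb k^{2s}\big(\chi(|k|^2/N^2)-\chi(4|k|^2/N^2)\big),\qquad J_N=\sum_{|k|\le M}\omega(k)|u_k|^2 .
$$

\begin{lemma}\label{tail}
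There are $\delta>0$ and quartic polynomials $Z_N$ such that, uniformly in $M$,
$$
\|Z_N\|_{L^2(\mu_s)}+\|L(J_N-Z_N)\|_{L^2(\mu_s)}\lesssim N^{-\delta},\qquad\|LZ_N\|_{L^2(\mu_s)}\lesssim N .
$$
\end{lemma}

\begin{proof}
We sum over $k_1-k_2+k_3-k_4=0$ with $k_2\notin\{k_1,k_3\}$ and $|k_i|\le M$. Let $\Omega$ and $\vartheta$ be the alternating sums of the $|k_i|^2$ and of the $\omega(k_i)$. Put $b=\vartheta/\Omega$ if $\Omega\ne0$, and $b=0$ otherwise. Then
$$
LJ_N=\frac i2\sum\vartheta\,u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4},\qquad\text{and we set}\qquad Z_N=-\frac12\sum b\,u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}.
$$
Thus $L_0Z_N$ is the part of $LJ_N$ with $\Omega\ne0$.

{\bf Step 1. The quartic terms.} Let $N_1\ge\dots\ge N_4$ be the sizes $\jb{k_i}$ in decreasing order. If $\vartheta\ne0$, then $N_1\sim N_2\gtrsim N$. We always have $|\vartheta|\lesssim N^{2s}$, which already gives $\|L_0Z_N\|_{L^2}\lesssim N$. Suppose that $N_3<N/100$. Then $N_1\sim N$. Moreover $|\vartheta|\lesssim N^{2s-2}(|\Omega|+N_3^2)$. This follows from the mean value theorem in the variable $|k|^2$ if the two large frequencies have opposite signs, and from $|\Omega|\sim N^2$ otherwise. Hence
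\begin{equation}\label{symbol}
\frac{|\vartheta|}{\jb\Omega}\lesssim N^{2s-2}\Big(\mathbf 1_{\{N_3<N/100,\ N_1\sim N\}}+\frac{\min(N_3,N)^2}{\jb\Omega}\Big).
\end{equation}
Fix $\Omega$, the smallest frequency, and the dyadic sizes. There remain $O(N_3N_1^{1+\varepsilon})$ quadruples. This is Lemma~\ref{count} if the two smallest frequencies have opposite signs, and the bound for circles otherwise. Summing over dyadic $N_1\gtrsim N$ and $N_3\le N_1$, we get
\begin{multline}\label{l2}
\sum\frac{\vartheta^2}{\jb\Omega^2}\prod_{i=1}^4n_{k_i}\lesssim N^{-2}+N^{4s-4}\sum_{N_1,N_3}\min(N_3,N)^4N_1^{1-4s+\varepsilon}N_3^{1-2s}\\
\lesssim N^{2-2s+\varepsilon}.
\end{multline}
This bounds $Z_N$ and the resonant part of $LJ_N$. It remains to estimate $L_1Z_N$.

{\bf Step 2. Reduction to the fourth chaos.} As in Lemma~\ref{goodlemma}, the diagonal part of $F$ contributes $O(\|Z_N\|)$, and so does the component of the rest in the sixth Wiener chaos. That rest is real valued and has purely imaginary coefficients. Its components of orders $0$ and $2$ are combinations of $1$ and of the $|u_k|^2-n_k$, by gauge and translation invariance. They must therefore vanish.

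In the component of order $4$, two frequencies $x,y$ of $Z_N$ are summed over. One of them is differentiated and the other is contracted. Adding the two possibilities gives, up to a numerical factor, the weight $\pm ib(n_x-n_y)$ if $x,y$ have opposite signs, and $\pm ib(n_x+n_y)$ if they have the same sign. Let $w,w'$ be the frequencies left in $Z_N$, and $y_1,y_2$ those left in $F$. The three pairs $(x,y)$, $(w,w')$ and $(y_1,y_2)$ all have signed sum $\pm l$, for some $l$. By \eqref{conv}, the squared norm is bounded by
\begin{equation}\label{four}
C\sum_{w,w'}n_wn_{w'}\jb l^{-2s}\Big(\sum_x|b|(n_x+n_y)\Big)^2 .
\end{equation}

The terms with $|x|,|y|\le10\jb l$ are bounded by \eqref{l2}. Indeed, we apply Cauchy--Schwarz with $\sum_kn_k<\infty$ and use $\jb l^{-2s}\lesssim\min(n_x,n_y)$.

In the other terms, $|x|\sim|y|\sim R$ and $\max(\jb w,\jb{w'})\sim W$, with $R,W$ dyadic. We have $N_3\sim\min(R,W)$ and $\max(R,W)\gtrsim N$. Moreover
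$$
\sum_{w,w'}n_wn_{w'}\jb l^{-2s}\lesssim W^{2-4s},\qquad\sum_x\jb\Omega^{-1}\lesssim R^{1+\varepsilon},
$$
because the level sets of $\Omega$ in $x$ are lines or circles. The second term of \eqref{symbol} thus contributes to the norm at most
$$
C\sum_{R,W}N^{2s-2}\min(R,W,N)^2\,W^{1-2s}R^{1-2s+\varepsilon}\lesssim N^{2-2s+\varepsilon}.
$$
The first term of \eqref{symbol} contributes $O(N^{-1})$ when $W\sim N$. When $R\sim N$, it gives $O(1)$ for the sum in $x$. If one of $w,w',y_1,y_2$ is larger than $N^{1/4}$, then two of them are $\gtrsim N^{1/4}$, and the resulting norm is $O(N^{(1-2s)/4})$.

{\bf Step 3. A cancellation.} We are left with the terms where $w,w',y_1,y_2$ have size at most $N^{1/4}$, and $|x|\sim|y|\sim N$. Here we keep the signs of the weights. If $x,y$ have opposite signs, then $|b|\lesssim N^{2s-3/2}$ and $|n_x-n_y|\lesssim N^{-2s-3/4}$. The sum in $x$ is $O(N^{-1/4})$. If they have the same sign, then
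$$
b=\frac{\omega(x)+\omega(y)}{|x|^2+|y|^2}+O(N^{2s-7/2}).
$$
The error contributes $O(N^{-3/2})$. The main part does not depend on $w,w'$. For each $l$, it gives a purely imaginary multiple of the real polynomial
$$
:\Big|\sum_{\substack{y_1+y_2=l\\|y_1|,|y_2|\le N^{1/4}}}u_{y_1}u_{y_2}\Big|^2:
$$
together with the complex conjugate of this multiple, the colons denoting Wick ordering. These two terms cancel. Since $s>1$, the lemma follows for $\varepsilon$ small.
\end{proof}

\section{Proof of Theorem~\ref{thm2} (polynomial growth)}\label{end}
Let $\lambda=2T^c$. Let $t_*$ be the first time at which $I^M$ reaches $\lambda$, and put $t_*=T$ if this does not happen on $[0,T]$. On $\{t\le t_*\}$ we may apply \eqref{liou}. Along the solution,
$$
\sup_{t\le t_*}|Z_N|^\lambda\le|Z_N(u^M(0))|^\lambda+\lambda\int_0^{t_*}|Z_N|^{\lambda-1}|LZ_N|\,dt .
$$
For large $T$, H\"older's inequality, hypercontractivity and Lemma~\ref{tail} therefore give
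$$
\Big\|\sup_{t\le t_*}|Z_N|\Big\|_{L^\lambda}+\Big\|\int_0^{t_*}|L(J_N-Z_N)|\,dt\Big\|_{L^\lambda}\lesssim T\lambda^3N^{-\delta/2}.
$$
On the range of $\Pi_M$ we have $E-E_K=\sum_{N\ge2K}J_N$. If $A$ is large enough and $K\ge T^A$, it follows that
$$
X_K:=\sup_{t\le t_*}\big|(E-E_K)(u^M(t))-(E-E_K)(u^M(0))\big|
$$
satisfies $\|X_K\|_{L^\lambda}\le K^{-\delta/4}$. Let $\Sigma'_M$ be the set where $X_K\ge1$ for some dyadic $K\ge T^A$. By Markov's inequality, $\mu_s(\Sigma'_M)\le e^{-\lambda}$ for large $T$.

Almost every $u$ belongs to $H^\sigma$ for $0<\sigma<s-1$. The solution $\Phi(t)u$ is then bounded in $H^\sigma$ on $[0,T]$, by \cite{HK}. Iterating the local theory of \cite{Bo1}, as in the approximation arguments of \cite{Bo2,Tz1}, one has $u^M\to\Phi(\cdot)u$ in $C([0,T];L^2)$.

Suppose that \eqref{growth} fails for such a $u$ and for some dyadic $K\ge T^A$. Then for all large $M$,
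$$
\max_{0\le t\le T}\big(E_K(u^M(t))-E_K(u^M(0))\big)\le T^c .
$$
If in addition $u\notin\Sigma'_M$, then $I^M(t)\le T^c+1<\lambda$ on $[0,t_*]$. This forces $t_*=T$ and $u\in\Sigma_M$. Up to a null set, the set where \eqref{growth} fails is thus contained in $\liminf_M(\Sigma_M\cup\Sigma'_M)$. By Proposition~\ref{odeprop} and Fatou's lemma, its measure is at most $2e^{-\lambda}\le e^{-T^c}$.

For the last assertion, apply this bound with an exponent in $]c,c(s)[$ and with $T=2^i$, and use the Borel--Cantelli lemma. The other values of $T$ follow, because the left side of \eqref{growth} is nondecreasing in $T$. Theorem~\ref{thm2} is proved.\qed

\end{document}
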